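\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\swapnumbers
\newtheoremstyle{scit}{\medskipamount}{\medskipamount}{\itshape}{}{\scshape}{:}{ }{}
\newtheoremstyle{scrm}{\medskipamount}{\medskipamount}{\normalfont}{}{\scshape}{:}{ }{}
\theoremstyle{scit}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{scrm}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\Cs}{$\mathrm{C}^*$}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Cv}{\mathcal C}
\newcommand{\Sr}{\mathcal S}
\newcommand{\JS}{\mathcal Z}
\DeclareMathOperator{\her}{Her}
\DeclareMathOperator{\dist}{dist}
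\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\ocap}{cap}

\begin{document}

\title[Measure completions]{Measure completions and classification of nuclear $\mathrm{C}^*$-algebras without $\mathcal Z$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We prove a classification theorem for separable simple nuclear \Cs-algebras of stable rank one which assumes neither $\JS$-stability nor the universal coefficient theorem. The trace simplex is replaced by the completion of the algebra in measure, where the size of a support is determined by Cuntz comparison. Two such algebras, both unital or both nonunital, are isomorphic precisely when there are an isomorphism of their completions and a compatible $KK$-equivalence, unit preserving in the unital case. The theorem applies to the crossed product of every minimal homeomorphism of an infinite compact metric space, whatever its mean dimension. There the completion depends only on the orbit structure away from sets which are small for all invariant measures. As an application we classify a class of crossed products of positive mean dimension. For minimal extensions of uniquely ergodic systems by boxes, in the manner of Lindenstrauss--Weiss and Giol--Kerr, ordered $K$-theory and mean dimension form a complete invariant.
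\end{abstract}

\maketitle

\section{Introduction}

\noindent
Crossed products by minimal homeomorphisms have guided Elliott's classification programme from its beginning. They were the motivation of Strung and Winter in \cite{SW}, where certain simple locally recursive subhomogeneous algebras, whose traces all induce the same state on $K_0$, were classified after tensoring with the Jiang--Su algebra $\JS$. The $\JS$-stable theory has since been completed. Unital separable simple nuclear $\JS$-stable algebras satisfying the universal coefficient theorem (UCT) are classified by $K$-theory and traces \cite{GLN,EGLN,TWW,CETWW,CGSTW}, and $\JS$-stability is equivalent to strict comparison \cite{OAI1,EHSSTW,Thi}.

This leaves out many minimal systems. The crossed product of a minimal homeomorphism of mean dimension zero is $\JS$-stable \cite{EN17}. On the other hand, Giol and Kerr \cite{GK} found the phenomena of Villadsen and Toms \cite{Vil,Toms} among systems of positive mean dimension. It is now known that the radius of comparison of the crossed product is exactly half the mean dimension \cite{OAI2}; see also \cite{Niu,EN26}. So the classification theorem reaches the systems of mean dimension zero and no others.

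Little is known about classification on the other side of this line. The closest result is that of Elliott, Li and Niu \cite{ELN}, who classified the Villadsen algebras over a suitable fixed seed space by $K_0$ and the radius of comparison, working directly with their inductive systems. Hirshberg and Phillips \cite{HP} showed that the Elliott invariant and the radius of comparison do not suffice for simple AH algebras in general. As far as we know, no abstract classification theorem has been available without $\JS$-stability, and no class of crossed products of positive mean dimension has been classified. We provide both.

Let $A$ be separable, simple and nonelementary. We say that a sequence $(x_n)$ in $A$ tends to zero \emph{in measure} if, for every $\epsilon>0$ and every nonzero $b\in A_+$, the element $(|x_n|-\epsilon)_+$ is eventually Cuntz subequivalent to $b$. This is the notion of smallness behind Lin's tracial approximation \cite{Lin01}, Phillips' large subalgebras \cite{Phi}, and the Cuntz-null sequences of Fu, Li and Lin \cite{FLL}. The bounded Cauchy sequences, modulo the null sequences, form a \Cs-algebra $\widehat A$, which we call the \emph{measure completion}. If $A$ is unital, finite and nuclear with strict comparison, then $\widehat A$ is Ozawa's uniform tracial completion \cite{Oza}. If in addition the trace is unique, it is the hyperfinite $\mathrm{II}_1$ factor. Without strict comparison, $\widehat A$ retains information which traces do not see.

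Our main result, Theorem~\ref{main}, concerns separable simple nuclear nonelementary algebras $A$ and $B$ of stable rank one, both unital or both nonunital. It says that $A\cong B$ if and only if there are an isomorphism $\theta:\widehat A\to\widehat B$ of measure completions and an invertible $\kappa\in KK(A,B)$, unit preserving in the unital case, such that
\[
(\iota_B)_*(\kappa)=[\theta\circ\iota_A]\quad\text{in }KK(A,\widehat B).
\]
Here $\iota_A$ and $\iota_B$ are the inclusions into the completions. Thus classification splits into a measurable part and a $K$-theoretic part, whether or not the algebras are regular. The UCT is not assumed either. For $\JS$-stable algebras, results avoiding the UCT can be found in \cite{Sch24} and, with group actions, in \cite{Act}; the new feature here is the absence of regularity.

The crossed product of every free minimal $\mathbb Z^d$-action has stable rank one \cite{LiN}, so all of these algebras are covered. We show that their completions depend only on the dynamics up to \emph{Lusin orbit equivalence}, that is, orbit equivalence which is continuous off sets that are uniformly small for all invariant measures. This allows us to remove the completion from the invariant for the standard kind of minimal system of positive mean dimension, obtained from a base system by attaching a free interval coordinate at certain times along each orbit (cf.\ \cite{LW,GK}). We call these systems \emph{box extensions}. Over uniquely ergodic bases, their crossed products are isomorphic if and only if the ordered $K$-theory and the mean dimension agree (Corollary~\ref{boxiff}). Every such base admits box extensions of every mean dimension in $[0,\infty]$. There is also an isomorphism theorem over bases with finitely many ergodic measures, which includes the diffeomorphisms of odd spheres that motivated \cite{SW}.

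To prove the main result we conjugate a $^*$-homomorphism $A\to\widehat B$ into $B$. The stable uniqueness theorem of Lin and Dadarlat--Eilers \cite{Lin02,DE}, in the form given by Gabe and Szab\'o \cite{GS}, supplies a path of unitaries over $\widehat B$ which does this after adding an infinite dimensional representation. We approximate the path in measure by a path over $B$. The errors are large in norm, but they have small support, and we rotate them out of the added representation into $B$. The rotation comes from the excision argument used by Matui and Sato for property (SI) \cite{MS}. With our notion of smallness, that argument needs only cancellation, not strict comparison. The idea of lifting from a tracial object by means of $KK$-theory is due to Schafhauser \cite{Sch20}, and we use his device from \cite{Sch24} of constructing a one-sided inverse twice. Cutting off a path of unitaries with a quasicentral element is a technique used in \cite{GS}.

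The paper is arranged in the following way. Sections~\ref{measure} and~\ref{completion} introduce convergence in measure and the completion. Section~\ref{rotating} constructs the rotations, and Section~\ref{lifting} uses them to lift $^*$-homomorphisms. Sections~\ref{lusin} and~\ref{boxes} treat Lusin orbit equivalence and box extensions. The main result and its applications are proved in Section~\ref{outlook}, which ends with the questions left open.

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convergence in measure}\label{measure}

\noindent
We write $\Sr$ for the class of separable simple nonelementary \Cs-algebras of stable rank one, $\K$ for the compact operators, and $N^+$ for a \Cs-algebra $N$ with a new unit adjoined. Cuntz subequivalence is denoted by $\precsim$. We often use the following consequence of \cite[Proposition 2.4]{Ror92}: if $a\precsim b$ and $g\geq0$ is a continuous function vanishing near $0$, then $g(a)=y^*y$ for some $y$ with $yy^*\in\her(b)$.

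\begin{defn}
Let $B\in\Sr$ and let $N$ be a \Cs-algebra containing $B$. For $0\ne b\in B_+$ and $\epsilon>0$ set
\[
S_N(b)=\{x\in N\mid x^*x\precsim b\text{ in }N\},\qquad
U_N(b,\epsilon)=\{x\in N\mid \dist(x,S_N(b))<\epsilon\}.
\]
The measure topology on $N$ is the group topology for which the sets $U_N(b,\epsilon)$ form a neighbourhood base at $0$.
\end{defn}

\begin{remarks}\label{basic}
(i) The set $S_N(b)$ is the norm closure of $\{cbd\mid c,d\in N\}$. It is invariant under adjoints and under multiplication by $N^+$. If $x\in S_N(b)$ and $x'\in S_N(b')$, then $|x+x'|\precsim b\oplus b'$.

Any two nonzero elements of $B_+$ have a common nonzero lower bound for $\precsim$, and by Glimm's halving lemma each dominates $b\oplus b$ for some $b\neq0$. Using separability, we may therefore fix $b_k\in B_+$ of norm one such that $b_{k+1}\oplus b_{k+1}\precsim b_k$ and every nonzero element of $B_+$ dominates some $b_k$. The sets
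\[
U_k(N)=U_N(b_k,2^{-k})
\]
satisfy $U_{k+1}(N)+U_{k+1}(N)\subset U_k(N)$ and form a neighbourhood base. Multiplication is uniformly continuous on bounded sets, and norm convergence implies convergence in measure.

(ii) We have
\begin{equation}\label{cut}
x\in U_N(b,\epsilon)\ \Longrightarrow\ (|x|-\epsilon)_+\precsim b\ \Longrightarrow\ x\in U_N(b,2\epsilon).
\end{equation}
Indeed, if $z\in S_N(b)$ and $\|x-z\|=\epsilon'<\epsilon$, then $q=(|x|-\epsilon)_+$ satisfies $(\epsilon-\epsilon')^2q^2\le qz^*zq$. For the second implication, $x$ is within $\epsilon$ of an element with absolute value $q$. Consequently, if $N$ is hereditary in $L$, the measure topology of $L$ restricts to that of $N$. A sequence of matrices of fixed size is null if and only if its entries are.

(iii) Let $B\subset N$ and $B'\subset N'$ be as above. A $^*$-homomorphism $\theta:N\to N'$ is continuous in measure if and only if every nonzero element of $B'_+$ dominates $\theta(b)$ for some nonzero $b\in B_+$. Sufficiency is clear. For necessity, apply \eqref{cut} with $\epsilon=1/2$ to the null sequence $\theta(b_k)$.

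(iv) Suppose $B$ is unital and nuclear with strict comparison. Then \eqref{cut} shows that a bounded sequence in $B$ is null in measure if and only if $\sup_{\tau\in T(B)}\tau(x_n^*x_n)\to0$.
\end{remarks}

\begin{notation}
For a \Cs-algebra $L\supset B$, write $L_\infty=\ell^\infty(L)/c_0(L)$ and view $L$ as the constant sequences. Let $J(L)\subset L_\infty$ be the closed ideal of bounded sequences which are null in measure.
\end{notation}

\begin{lemma}\label{diagonal}
Let $B\in\Sr$ and $L\supset B$.
\begin{enumerate}
\item Let $P_1,P_2,\dots$ be $^*$-polynomials in one variable with coefficients in $L_\infty$. Suppose that for each $m$ some contraction $s\in J(L)$ satisfies $\|P_i(s)\|<1/m$ for $i\le m$. Then some contraction $s\in J(L)$ satisfies $P_i(s)=0$ for all $i$.
\item If $D\subset L_\infty$ is a separable \Cs-subalgebra, there is a positive contraction $e\in J(L)$ which commutes with $D$ and is a unit for $D\cap J(L)$.
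\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix representatives of the coefficients, and let $(s^{(m)}_n)_n$ be contractions representing the $m$th approximate solution. Choose $n_1<n_2<\cdots$ such that, for $n\geq n_m$, the element $s_n^{(m)}$ lies in $U_m(L)$ and satisfies the first $m$ relations to within $1/m$. Put $s_n=s^{(m)}_n$ for $n_m\le n<n_{m+1}$.

(ii) Apply (i) to an approximate unit of $D\cap J(L)$ which is quasicentral in $D$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The measure completion}\label{completion}

\begin{defn}
The measure completion $\widehat B$ of $B\in\Sr$ is the quotient of the \Cs-algebra of bounded sequences in $B$ which are Cauchy in measure by the ideal of those which are null in measure.
\end{defn}

The canonical map $\iota_B:B\to\widehat B$ is injective. Otherwise it would vanish, and by \eqref{cut} all nonzero positive elements of $B$ would be Cuntz equivalent. Then $B$ would be purely infinite, contradicting stable rank one. So $\widehat B$ contains $B$ and carries a measure topology. An \emph{isomorphism of measure completions} is a $^*$-isomorphism which is a homeomorphism for these topologies.

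\begin{prop}\label{complete}
Let $B\in\Sr$. The measure topology on $\widehat B$ is Hausdorff and restricts to that of $B$. Every bounded Cauchy sequence in $B$ converges to the element it represents, and every bounded Cauchy sequence in $\widehat B$ converges.
\end{prop}

\begin{proof}
Let $V_k$ consist of the elements of $\widehat B$ having a representing sequence in $U_k(B)$. An element of $U_k(\widehat B)$ has the form $cb_kd+r$ with $\|r\|<2^{-k}$. Lifting $c$, $d$ and $r$ shows that $U_k(\widehat B)\subset V_k$.

\underline{Claim:} For each $k$ there is $m$ with $V_m\subset U_k(\widehat B)$.

Let $g(t)=\min(2t,1)$. Choose pairwise orthogonal nonzero positive elements $f_n\in\her((b_k-1/2)_+)$, $n\geq1$, with $f_n\precsim b_n$. Note that $g(b_k)f_n=f_n$. Put $\epsilon_n=2^{-k-n-1}$ and take $m$ with $U_m(B)\subset U_B(f_1,\epsilon_1)$. Given $x\in V_m$, passing to a subsequence yields a representing sequence with $x_0=0$ and
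\[
z_n:=x_n-x_{n-1}\in U_B(f_n,\epsilon_n),\qquad n\geq1.
\]
We construct contractions $w_n\in B$, starting with $w_0=0$, such that
\[
w_n-w_{n-1}\in\overline{f_nB},\qquad \|x_n(1-w_n^*w_n)^{1/2}\|\le\epsilon_1+\dots+\epsilon_n.
\]
Given $w_{n-1}$, let $T=(1-w_{n-1}^*w_{n-1})^{1/2}$. Since $z_nT\in U_B(f_n,\epsilon_n)$, there is a contraction $d\in\overline{f_nB}$ with $\|z_nT(1-d^*d)^{1/2}\|<\epsilon_n$. Put $w_n=w_{n-1}+dT$. As $w_{n-1}^*d=0$, we have $1-w_n^*w_n=T(1-d^*d)T$. So $w_n$ is a contraction and
\[
\|x_n(1-w_n^*w_n)^{1/2}\|=\|x_nT(1-d^*d)^{1/2}\|\le\|x_{n-1}T\|+\epsilon_n.
\]
The sequence $(w_n)$ is Cauchy, because $w_n-w_{n-1}\in U_n(B)$. Its class $w$ satisfies $g(b_k)w=w$ and $\|x-xw^*w\|\le2^{-k-1}$. Since $xw^*w\in S_{\widehat B}(b_k)$, the claim follows.

Thus the $V_k$ form a neighbourhood base in $\widehat B$. If $(x_n)$ represents $x$, then $x-x_n\in V_k$ for large $n$, so $x_n\to x$. If $x\in V_k$, every sequence representing $x$ is eventually in $U_{k-1}(B)$. This gives $\bigcap_kV_k=\{0\}$ and $B\cap V_k\subset U_{k-1}(B)$. Finally, given a bounded Cauchy sequence $(y_n)$ in $\widehat B$, choose $x_n\in B$ with $\|x_n\|\le\|y_n\|$ and $y_n-x_n\in V_n$. Then $(x_n)$ is Cauchy in $B$, and its class is the limit of $(y_n)$.
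\end{proof}

\begin{cor}\label{extend}
Let $A,B\in\Sr$.
\begin{enumerate}
\item A $^*$-homomorphism $A\to\widehat B$ which is continuous in measure extends uniquely to a continuous $^*$-homomorphism $\widehat A\to\widehat B$.
\item There is a continuous $^*$-homomorphism $\rho_A:\K\otimes\widehat A\to\widehat{\K\otimes A}$ extending $\iota_{\K\otimes A}$. Every isomorphism $\theta:\widehat A\to\widehat B$ of measure completions induces an isomorphism $\theta^s$ between the measure completions of $\K\otimes A$ and $\K\otimes B$, with $\theta^s\rho_A=\rho_B(\id\otimes\theta)$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Define the extension by taking limits. It is continuous by Remark~\ref{basic}(iii).

(ii) The inclusions $M_k(A)\subset\K\otimes A$ induce compatible maps on the $M_k(\widehat A)$, and these define $\rho_A$. By Remark~\ref{basic}(iii) and part (i), the restriction of $\rho_B(\id\otimes\theta)$ to $\K\otimes A$ extends to a continuous map $\theta^s$. The stated identity holds by density, and it shows that $(\theta^{-1})^s$ is inverse to $\theta^s$.
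\end{proof}

\begin{prop}\label{sr1}
If $B\in\Sr$, then $\widehat B$ has stable rank one.
\end{prop}

\begin{proof}
\underline{Claim:} For each $k$ there is $m(k)$ with the following property. Let $u\in B^+$ be unitary, $h\in B^+$ positive and $z\in U_{m(k)}(B)$, with $\|h\|,\|z\|\le2$. Then $x=uh+z$ satisfies $\|x-u'|x|\|<2^{-k}$ for some unitary $u'\in B^+$ with $u'-u\in U_k(B^+)$.

Arguing by contradiction, it suffices to treat a unitary $u$ and a positive element $h$ in $(B^+)_\infty$, together with $z\in J(B^+)$, and to find a unitary $u'\in u+J(B^+)$ with $x=u'|x|$. Choose $e$ as in Lemma~\ref{diagonal}(ii) for $D=\mathrm C^*(u,h,z)$, and put $y=x+u(1-e)$. We have $x(1-e)=uh(1-e)$ and $|x|(1-e)=h(1-e)$, whence $|y|=|x|+1-e$. Since $B^+$ has stable rank one, $y=u'|y|$ for some $u'$ represented by a sequence of unitaries. Multiplying this equation by $1-e$ gives
\[
(u-u')(h+1-e)(1-e)=0.
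\]
As $(1-e)^2\le(h+1-e)(1-e)$, we get $(u-u')(1-e)=0$. So $u'-u\in J(B^+)$ and $x=y-u(1-e)=u'|x|$. This proves the claim.

Now let $x\in(\widehat B)^+$ be a contraction and $k\geq1$. Represent $x$ by contractions $x_n\in B^+$, $n\geq0$, with $x_n-x_{n-1}\in U_{m(k+n)}(B)$. Choose a unitary $u_0$ and $h_0\geq0$ in $B^+$ with $\|x_0-u_0h_0\|<2^{-k}$. Applying the claim repeatedly, we find unitaries $u_n$ and positive elements $h_n$ of norm at most $2$ such that
\[
u_n-u_{n-1}\in U_{k+n}(B^+),\qquad \|(u_nh_n-x_n)-(u_{n-1}h_{n-1}-x_{n-1})\|<2^{-k-n}.
\]
The sequences $(u_n)$ and $(u_nh_n)$ are Cauchy in measure, hence so is $(h_n)$. Their limits give a unitary $u$ and a positive element $h$ in $(\widehat B)^+$ with $\|x-uh\|\le2^{1-k}$. Finally, $uh$ is a norm limit of invertibles.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rotating null sequences into a corner}\label{rotating}

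\begin{defn}
Let $B\in\Sr$ and let $N\supset B$ have stable rank one. We call $B\subset N$ a dense inclusion if the measure topology on $N$ is Hausdorff and restricts to that of $B$, and if every element of $N$ is the limit in measure of a bounded sequence in $B$.

A $^*$-homomorphism $\theta:A\to N$ is large if for every nonzero $a\in A_+$ there is a nonzero $b\in B_+$ with $b\precsim\theta(a)$ in $N$.
\end{defn}

By Section~\ref{completion}, $B\subset\widehat B$ is a dense inclusion.

\begin{notation}\label{setup}
In this section and the next, $B\subset N$ is a dense inclusion and $A$ is a separable simple nuclear \Cs-algebra which is nonelementary and \emph{nonunital}. The letter $E$ stands for either $B$ or $N$.

The bounded sequences in $E$ which converge in measure in $N$ form the \Cs-algebra $\Cv_E=E_\infty\cap(N+J(N))$. Taking limits gives an exact sequence
\[
0\longrightarrow J(E)\longrightarrow\Cv_E\xrightarrow{\ \lim\ }N\longrightarrow0 .
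\]
A \emph{lift over $E$} of a $^*$-homomorphism $\theta:A\to N$ is a completely positive contraction $\theta_E:A\to\Cv_E$ with $\lim\circ\,\theta_E=\theta$. Lifts exist by the Choi--Effros theorem, and $\theta$ is its own lift over $N$.

Fix a faithful representation $\gamma$ of $A$ on a separable Hilbert space $H$, of infinite multiplicity and with infinite dimensional null space. Let $\K=\K(\mathbb C\oplus H)$ and
\[
L(E)=\mathcal B(\mathbb C\oplus H)\otimes1+\K\otimes E\ \subset\ \mathcal B(\mathbb C\oplus H)\otimes E^+ .
\]
Let $p$ be the projection onto $\mathbb C$, and identify $E$ with $p(\K\otimes E)p$. Then $J(L(E))\subset(\K\otimes E)_\infty$ and $pJ(L(E))p=J(E)$.
\end{notation}

The next lemma replaces strict comparison. It says that a fixed element of $B$ has room for any null sequence, even after other null sequences have been removed from it.

\begin{lemma}\label{room}
Let $b,\bar b\in B$ be positive of norm one with $\bar bb=b$. Let $Z\subset J(L(E))$ be separable and let $e\in J(L(E))$ be positive. Then there is $t\in J(L(E))$ with
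\[
t^*t=e,\qquad \bar bt=t,\qquad Zt=0.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{diagonal}(ii) there is a positive contraction $f\in J(L(E))$ which commutes with $b$ and $\bar b$ and is a unit for $Z$. The positive element $y=(1-f)b\in E_\infty$ satisfies $\bar by=y$, $Zy=0$ and $b-y\in J(E)$. Represent it by positive elements $y_n$.

Choose orthogonal positive elements $c,c'\in B$ of norm one in $\her((b-1/4)_+)$, and a nonzero $b'\in B_+$ with $b'\oplus b'\precsim(c'-1/2)_+$. For large $n$ there is $z_n\in S_E(b')$ with $\|b-y_n-z_n\|<1/8$. Then $b\le(y_n-1/8)_++|\operatorname{Re}z_n|+1/4$, so
\[
c\oplus c'\precsim(b-1/4)_+\precsim(y_n-1/8)_+\oplus(c'-1/2)_+ .
\]
In an algebra of stable rank one, $c\oplus c'\precsim a\oplus(c'-\epsilon)_+$ with $\epsilon>0$ implies $c\precsim a$ \cite[Theorem 4.3]{RW}. Hence $c\precsim(y_n-1/8)_+$ for large $n$.

Represent $e$ by positive elements $e_n$. As $c$ does not depend on $n$, there are $\epsilon_n\to0$ such that $(e_n-\epsilon_n/2)_+\precsim c$ for large $n$. So $(e_n-\epsilon_n)_+=t_n^*t_n$ with $t_nt_n^*\in\her((y_n-1/8)_+)$. The class $t$ of $(t_n)$ satisfies $t^*t=e$ and $g(y)t=t$, where $g(\lambda)=\min(8\lambda,1)$. The assertion follows.
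\end{proof}

We shall need the following standard formula; compare \cite[Lemma 3.1]{MS}.

\begin{lemma}\label{excision}
For $\F\subset A^+$ finite and $\eta>0$ there are a pure state $\omega$ of $A$ and elements $c_1,\dots,c_m\in A^+$ and $d_1,\dots,d_m\in A$ such that
\[
\Big\|a-\sum_{i,j}\omega(d_i^*ad_j)\,c_i^*c_j\Big\|<\eta\quad\text{for }a\in\F.
\]
\end{lemma}

\begin{proof}
Approximate the identity of $A^+$ on $\F$ by $\sigma\rho$, where $\rho:A^+\to M_m$ and $\sigma:M_m\to A^+$ are unital and completely positive. The positive matrix $(\sigma(e_{ij}))$ is a finite sum of matrices of the form $(c_i^*c_j)$. After replacing $\rho$ by a multiple, we may thus assume that $\sigma(e_{ij})=c_i^*c_j$.

Let $(\pi,\xi)$ be the GNS representation of a pure state $\omega$ of $A$. Its extension to $A^+$ is faithful and contains no nonzero compact operator, since $A$ is simple, nonunital and nonelementary. By the matrix form of Glimm's lemma \cite[Section 1.7]{BO}, $\rho$ is a point-norm limit of maps $V^*\pi(\,\cdot\,)V$. By Kadison's transitivity theorem, $Ve_i=\pi(d_i)\xi$ for suitable $d_i\in A$.
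\end{proof}

\begin{prop}\label{rotation}
Let $\theta:A\to N$ be large, let $\theta_E$ be a lift over $E$, and let $Z\subset J(L(E))$ be separable. Then there is a skew-adjoint $X\in J(L(E))$ such that the unitaries $R_t=\exp(tX)$ have the following properties:
\begin{enumerate}
\item $R_t$ commutes with $\theta_E(a)\oplus\gamma(a)$ for all $a\in A$;
\item $R_t$ commutes with $Z\cap J(E)$;
\item $R_1ZR_1^*\subset J(E)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $Z$ is a \Cs-subalgebra with $pZ\subset Z$. Extend $\theta_E$ and $\gamma$ to $A^+$ by sending the unit to $p$ and to $1-p$, respectively. Lemma~\ref{diagonal}(ii) gives a positive contraction $e\in(1-p)J(L(E))(1-p)$ which commutes with $\gamma(A^+)$ and satisfies $ez=(1-p)z$ for $z\in Z$.

\underline{Claim:} There is $s\in J(L(E))$ with
\begin{equation}\label{seq}
s^*s=e,\qquad ps=s,\qquad Zs=0,\qquad \theta_E(a)s=s\gamma(a)\ \text{ for }a\in A.
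\end{equation}

Let $1\in\F\subset A^+$ be a finite self-adjoint set of contractions, and let $\eta>0$. Apply Lemma~\ref{excision} to $\F^2=\{aa'\mid a,a'\in\F\}$, and choose $\delta>0$ with $\delta(\sum_i\|c_i\|)^2<\eta$. Since $\omega$ can be excised \cite[Proposition 2.2]{AAP}, there is $h\in A_+$ of norm one with
\[
\|h(d_i^*ad_j-\omega(d_i^*ad_j))h\|<\delta/4\quad\text{for }a\in\F^2\text{ and all }i,j.
\]
The same estimate holds, with $\delta$ in place of $\delta/4$, for $\bar h=\min(2h,1)$. Now apply largeness to $(h-1/2)_+$. We obtain positive $b,\bar b\in B$ of norm one and $q\in N$ with
\[
\bar bb=b,\qquad q^*q=\bar b,\qquad\theta(\bar h)q=q .
\]

Lift $q$ to $\tilde q\in\Cv_E$ and put $y_i=\theta_E(d_i)\tilde q$. For $a\in\F^2$, the element
\[
y_i^*\theta_E(a)y_j-\omega(d_i^*ad_j)\bar b\in\Cv_E
\]
has a limit of norm less than $\delta$. So it lies within $\delta$ of some $z_{a,i,j}\in J(E)$. By Lemma~\ref{room} there is $t\in J(L(E))$ with $t^*t=e$, $\bar bt=t$, $z_{a,i,j}t=0$ and $Zy_it=0$ for all $a,i,j$. Put
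\[
s=\sum_iy_i\,t\,\gamma(c_i).
\]
Then $ps=s$ and $Zs=0$. For $a\in\F^2$, the element $s^*\theta_E(a)s$ is within $\eta$ of $\sum_{i,j}\omega(d_i^*ad_j)\gamma(c_i)^*e\gamma(c_j)$, and hence within $2\eta$ of $e\gamma(a)$. In particular $\|s^*s-e\|\le2\eta$. Expanding the square and using $\theta_E(a)^*\theta_E(a)\le\theta_E(a^*a)$, we also get
\[
\|\theta_E(a)s-s\gamma(a)\|^2\le8\eta\quad\text{for }a\in\F .
\]
After rescaling $s$ to a contraction, Lemma~\ref{diagonal}(i) proves the claim.

Set $X=\frac\pi2(s-s^*)$. Since $s=ps(1-p)$, property (i) follows from \eqref{seq}. For $z\in Z$ we have $s^*z=0$ and $spz=0$, so $Xpz=0$. This and its adjoint give (ii). For $y=(1-p)z$ we have
\[
(s-s^*)y=sy,\qquad (s-s^*)sy=-y .
\]
So $R_1z=pz+sy=pR_1z$. Applying this to $z$ and to $z^*$ gives (iii).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lifting homomorphisms along $(\F,\eta)$-paths}\label{lifting}

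\noindent
We keep Notation~\ref{setup}. For nonseparable $N$, the group $KK(A,N)$ is the inductive limit of the groups $KK(A,D)$ over the separable subalgebras $D\subset N$. By a \emph{cycle} we mean a $^*$-homomorphism $\Phi:A\to L(B)$ with $\Phi(a)-0\oplus\gamma(a)\in\K\otimes B$ for all $a$. Its class $[\Phi]\in KK(A,B)$ is the class of the Cuntz pair $(\Phi,0\oplus\gamma)$.

\begin{defn}
Let $\Phi$ be a cycle and $\theta:A\to N$ a $^*$-homomorphism. A path from $\Phi$ to $\theta$ is a norm continuous path $(u_t)_{t\geq0}$ of unitaries in $1+\K\otimes N$ such that $u_0=1$ and
\[
\lim_{t\to\infty}\|u_t\Phi(a)u_t^*-\theta(a)\oplus\gamma(a)\|=0\quad\text{for }a\in A.
\]
For $\F\subset A$ finite and $\eta>0$, it is an $(\F,\eta)$-path if this norm is at most $\eta$ for all $a\in\F$ and all $t\geq0$.
\end{defn}

\begin{prop}\label{stable}
Let $\theta:A\to N$ be a $^*$-homomorphism whose class in $KK(A,N)$ is the image of $\kappa\in KK(A,B)$. Then there are a cycle $\Phi$ with $[\Phi]=\kappa$ and a path from $\Phi$ to $\theta$.
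\end{prop}

\begin{proof}
We use three known facts, valid for every separable \Cs-algebra $D$.
\begin{itemize}
\item[(a)] Since $A$ is nuclear, $\gamma\otimes1$ is absorbing \cite{Kas}. Having infinite multiplicity, it is so asymptotically \cite[Section 2]{DE}: for every $^*$-homomorphism $\sigma:A\to\mathcal M(\K\otimes D)$ there is a norm continuous path of unitaries $W_t$ with $W_t(\sigma\oplus\gamma)W_t^*\to\gamma$ in point-norm.
\item[(b)] Every element of $KK(A,D)$ is the class of a Cuntz pair whose second entry is a prescribed absorbing representation; see \cite{Tho} and \cite[Section 5]{CGSTW}.
\item[(c)] If a Cuntz pair $(\Phi,\Psi)$ has class zero, there are a representation $\sigma$ and a norm continuous path of unitaries $w_t\in1+M_2(\K\otimes D)$ with $w_0=1$ and $w_t(\Phi\oplus\sigma)w_t^*\to\Psi\oplus\sigma$ in point-norm. This is the main theorem of \cite{GS} for the trivial group.
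\end{itemize}
Choose $\Phi$ by (b). For a large enough separable $D\subset N$ containing $B$ and $\theta(A)$, the pair $(\Phi,\theta\oplus\gamma)$ has class zero in $KK(A,D)$. With $w_t$ and $W_t$ as above, the unitaries $(1\oplus W_t)(w_t\oplus1)(1\oplus W_t)^*$ start at $1$ and differ from $1$ by compact operators over $D$. They conjugate $\Phi\oplus\gamma$ asymptotically to $\theta\oplus\gamma\oplus\gamma$. It remains to identify $\gamma\oplus\gamma$ with $\gamma$ by a scalar unitary and to replace $\Phi$ by $\Phi\oplus\gamma$.
\end{proof}

The next lemma is the heart of the paper. It improves a path as much as we wish, at the cost of changing $\Phi$ a little in norm and $\theta$ a little in measure. We write $x\approx_\delta y$ for $\|x-y\|\le\delta$.

\begin{lemma}\label{step}
Let $\theta:A\to N$ be large, and suppose there is an $(\F,\eta)$-path from $\Phi$ to $\theta$. Let $\F'\subset A$ be finite, $\eta'>0$ and $k\in\mathbb N$. Then there are a norm continuous path $(V_t)_{t\in[0,1]}$ of unitaries in $1+\K\otimes B$ with $V_0=1$, and a unitary $c\in1+U_k(N)$, such that
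\begin{enumerate}
\item $V_t\Phi(a)V_t^*\approx_{9\eta}\Phi(a)$ for $a\in\F$ and $t\in[0,1]$;
\item there is an $(\F',\eta')$-path from $\Ad(V_1)\Phi$ to $\Ad(c)\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(u_t)$ be the given path and let $\theta_B$ be a lift of $\theta$ over $B$. Put $\Theta=\theta\oplus\gamma$, $\Theta_B=\theta_B\oplus\gamma$ and $\delta=\eta'/7$. After reparametrizing, we may assume that
\begin{equation}\label{tail}
u_t\Phi(a)u_t^*\approx_\delta\Theta(a)\quad\text{for }a\in\F'\text{ and }t\geq1 .
\end{equation}
We first construct $V_t$ and $c$ in the sequence algebras. Consider the subalgebra
\[
\mathcal L=\mathcal B(\mathbb C\oplus H)+\K\otimes\Cv_B\subset L(B)_\infty .
\]
The limit map extends to a surjective $^*$-homomorphism $\mathcal L\to L(N)$. Its kernel lies in $J(L(B))$, and $y-\lim y\in J(L(N))$ for all $y\in\mathcal L$.

\underline{Step 1:} \emph{Approximating the path over $B$.} Lift $(u_t)_{t\in[0,1]}$ to a path of unitaries $\tilde u_t\in1+\K\otimes\Cv_B$ with $\tilde u_0=1$. Let $D\subset\mathcal L$ be the \Cs-algebra generated by $\Phi(A)$ and the $\tilde u_t$. Choose $e\in J(L(B))$ for $D$ as in Lemma~\ref{diagonal}(ii). There is a unital $^*$-homomorphism
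\[
\chi:C([0,1],D)\to L(B)_\infty,\qquad \chi(f\otimes d)=f(1-e)d .
\]
It vanishes on $C_0((0,1],D\cap J(L(B)))$, so
\begin{equation}\label{fibre}
\|\chi(G)\|\le\max\Big(\|G(0)\|,\ \sup_{\lambda\in[0,1]}\|\lim G(\lambda)\|\Big)\quad\text{for }G\in C([0,1],D).
\end{equation}
Let $v_t$ be the image under $\chi$ of the function $\lambda\mapsto\tilde u_{\lambda t}$. This is a path of unitaries in $1+(\K\otimes B)_\infty$ with $v_0=1$ and $v_t-\tilde u_t\in J(L(B))$. For $a\in\F$ we have $\|[u_\lambda,\Phi(a)]\|\le2\eta$ for all $\lambda$. Hence \eqref{fibre} gives $\|[v_t,\Phi(a)]\|\le2\eta$.

\underline{Step 2:} \emph{Rotating over $B$.} For $a\in\F'$, \eqref{tail} provides $z_a\in J(L(B))$ with
\[
v_1\Phi(a)v_1^*\approx_\delta\Theta_B(a)+z_a .
\]
For $a\in\F$ we have $\Phi(a)\approx_\eta\Theta(a)$. So $\Phi(a)\approx_{2\eta}p\Phi(a)p\oplus\gamma(a)$, and there is $z_a'\in J(B)$ with $p\Phi(a)p\approx_\eta\theta_B(a)+z_a'$.

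Apply Proposition~\ref{rotation} over $B$ to the set of all $z_a$ and $z'_a$, and call the resulting unitaries $R_t$. Put $V_t=R_tv_t$. For $a\in\F$, the element $\Phi(a)$ is within $3\eta$ of $\Theta_B(a)+z'_a$, which commutes with $R_t$. Therefore
\begin{equation}\label{eight}
\|[V_t,\Phi(a)]\|\le8\eta\quad\text{for }a\in\F\text{ and }t\in[0,1].
\end{equation}
For $a\in\F'$ we get
\begin{equation}\label{psi}
V_1\Phi(a)V_1^*\approx_\delta\Psi(a):=\Theta_B(a)+R_1z_aR_1^* .
\end{equation}
Note that $\Psi(a)-\Theta(a)$ lies in the corner $J(N)$.

\underline{Step 3:} \emph{Rotating over $N$.} The unitary $w=V_1u_1^*$ lies in $1+J(L(N))$. By \eqref{tail} and \eqref{psi}, we have $w\Theta(a)w^*\approx_{2\delta}\Psi(a)$ for $a\in\F'$. Apply Proposition~\ref{rotation} over $N$, with $\theta$ as its own lift, to $w-1$ and the elements $\Psi(a)-\Theta(a)$. The resulting unitaries $R_t'$ commute with both $\Theta(a)$ and $\Psi(a)$. So the unitaries $w_t=R_t'wR_t'^*$ satisfy
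\begin{equation}\label{wt}
w_t\Theta(a)w_t^*\approx_{2\delta}\Psi(a)\quad\text{for }a\in\F'\text{ and }t\in[0,1].
\end{equation}
Moreover, $c:=w_1$ lies in $1+J(N)$, so that $\Ad(c)\Theta=\Ad(c)\theta\oplus\gamma$. Define
\[
u_t'=\begin{cases}w_tu_1V_1^*,&0\le t\le1,\\ c\,u_tV_1^*,&t\geq1.\end{cases}
\]
Then $u_0'=1$. By \eqref{tail} and \eqref{wt},
\begin{equation}\label{five}
\Ad(u_t'V_1)\Phi(a)\approx_{5\delta}\Ad(c)\Theta(a)\quad\text{for }a\in\F'\text{ and }t\geq0 .
\end{equation}

\underline{Step 4:} \emph{Passing to representatives.} Lift $(V_t)$ and $(R_t')$ to paths of unitaries starting at $1$ in $1+\ell^\infty(\K\otimes B)$ and in $1+\ell^\infty(\K\otimes N)$, respectively. Represent $c$ by unitaries $c_n\in1+N$. Define $w_{t,n}$ and $u'_{t,n}$ from the $n$th entries by the formulas above.

For large $n$ we have $c_n-1\in U_k(N)$, and \eqref{eight} and \eqref{five} hold with $9\eta$ and $6\delta$. As $t\to\infty$, the maps $\Ad(u'_{t,n}V_{1,n})\Phi=\Ad(c_nu_t)\Phi$ converge in point-norm to $\Ad(c_n)\theta\oplus\gamma$. The path $t\mapsto u'_{t,n}$ has a jump at $t=1$ of size $\|w_{1,n}-c_n\|$, which tends to zero. For large $n$ we can close it by a short path of unitaries, increasing the error to at most $7\delta=\eta'$.
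\end{proof}

\begin{theorem}\label{lift}
Let $B\subset N$ be a dense inclusion, and let $A$ be separable, simple, nuclear, nonelementary and nonunital. Let $\theta:A\to N$ be a large $^*$-homomorphism whose class in $KK(A,N)$ is the image of $\kappa\in KK(A,B)$. Then there is a sequence of unitaries $c_n\in1+N$, Cauchy in measure, such that $\Ad(c_n)\theta$ converges in point-norm to a $^*$-homomorphism $\varphi:A\to B$ with $[\varphi]=\kappa$.
\end{theorem}

\begin{proof}
Let $\emptyset=\F_0\subset\F_1\subset\cdots$ be finite sets with dense union in $A$. Proposition~\ref{stable} gives a cycle $\Phi$ of class $\kappa$ and an $(\F_0,1)$-path from $\Phi$ to $\theta$. Unitary conjugates of $\theta$ are large, so we can apply Lemma~\ref{step} repeatedly. Concatenating the results gives a path $(V_t)_{t\geq0}$ of unitaries in $1+\K\otimes B$ with $V_0=1$, and unitaries $c_n\in1+N$ with $c_0=1$. Writing $\Phi_t=\Ad(V_t)\Phi$, we have for every $n$:
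\begin{itemize}
\item $\Phi_t(a)\approx_{9\cdot2^{-n}}\Phi_n(a)$ for $a\in\F_n$ and $t\in[n,n+1]$;
\item there is an $(\F_n,2^{-n})$-path from $\Phi_n$ to $\Ad(c_n)\theta$;
\item $c_{n+1}-c_n\in U_{n+1}(N)$.
\end{itemize}
By the first property, $\Phi_t$ converges in point-norm to a cycle $\Phi_\infty$. By the second, evaluated at the start of each path, $\Ad(c_n)\theta\oplus\gamma$ has the same limit. Thus $\Phi_\infty=\varphi\oplus\gamma$, where $\varphi=\lim_n\Ad(c_n)\theta$ takes values in $B$. The family $(\Phi_t)_{t\in[0,\infty]}$ is a homotopy of cycles, so $[\varphi]=\kappa$. By the third property, $(c_n)$ is Cauchy in measure.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lusin orbit equivalence}\label{lusin}

\noindent
A \emph{system} $(X,G)$ will be a free minimal action of $G=\mathbb Z^d$, for some $d\geq1$, on a compact metrizable space. We write $A_X=C(X)\rtimes G$, with canonical unitaries $u_g$. This algebra is simple and nuclear and satisfies the UCT, and its traces correspond to the invariant probability measures. It has stable rank one by \cite{LiN}. For a Borel set $E\subset X$, let $\ocap(E)$ be the supremum of $\mu(E)$ over all invariant probability measures $\mu$.

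Two further known facts are needed. First, every nonzero positive element of $A_X$ Cuntz dominates a nonzero element of $C(X)_+$; see \cite[Lemma 3.2]{RS}. Second, the action has dynamical comparison \cite{Nar}. In particular, $f\precsim f'$ in $A_X$ whenever $f,f'\in C(X)_+$ satisfy $\mu(f>0)<\mu(f'>0)$ for all invariant $\mu$. By minimality, these facts give for each nonzero $b\in(A_X)_+$ an $\eta>0$ such that
\begin{equation}\label{cos}
f\in C(X),\quad\ocap(f\neq0)<\eta\quad\Longrightarrow\quad f\in S_{A_X}(b).
\end{equation}

\begin{defn}
A Borel map from a subset of $X$ to a metric space is Lusin if, for every $\eta>0$, it is defined and continuous on a compact set $K$ with $\ocap(X\setminus K)<\eta$.

A Lusin orbit equivalence between systems $(X,G)$ and $(X',G')$ is a Borel bijection $h$ between invariant Borel subsets, with complements of capacity zero, such that
\begin{enumerate}
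\item $h$ maps orbits onto orbits, and $h$ and $h^{-1}$ are Lusin;
\item for each $g\in G$, the map $\sigma_g$ with values in $G'$ defined by $h(gx)=\sigma_g(x)h(x)$ is Lusin, and likewise for $h^{-1}$.
\end{enumerate}
\end{defn}

Let $f$ be a bounded Lusin function. By Tietze's theorem there are $f_n\in C(X)$, with the same bound, which agree with $f$ off sets of capacity less than $1/n$. By \eqref{cos} they converge to an element of $\widehat{A_X}$ which depends only on $f$; we again denote it by $f$. This identification is an equivariant $^*$-homomorphism. Again by \eqref{cos}, Lusin functions whose supports have capacity tending to zero are null in measure.

\begin{prop}\label{oe}
A Lusin orbit equivalence $h$ induces an isomorphism $\theta_h:\widehat{A_X}\to\widehat{A_{X'}}$ of measure completions. For $g\in G$ and bounded Lusin functions $f$ it satisfies
\[
\theta_h(f)=f\circ h^{-1},\qquad \theta_h(u_g)=\sum_{g'\in G'}u_{g'}1_{h(\{\sigma_g=g'\})},
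\]
where the series converges in measure.
\end{prop}

\begin{proof}
An orbit equivalence induces a bijection of the invariant measures, so $h$ preserves capacity. It follows that composition with $h$ or $h^{-1}$ preserves Lusin functions.

The partial sums of the series are partial isometries. Since $\sigma_g$ takes only finitely many values on a compact set where it is continuous, they converge in measure, and their source and range projections converge to $1$. So the limit $U_g$ is unitary. It is determined by the identities $U_g1_{h(E)}=u_{g'}1_{h(E)}$, where $1_E$ is Lusin and $E\subset\{\sigma_g=g'\}$. Multiplying by such indicator functions, one checks that
\[
U_gU_k=U_{g+k},\qquad U_g(f\circ h^{-1})U_g^*=(u_gfu_g^*)\circ h^{-1}.
\]
We therefore obtain a $^*$-homomorphism $A_X\to\widehat{A_{X'}}$.

By freeness there are $f\in C(X)_+$ of norm one whose supports have arbitrarily small capacity. For nonzero $b\in(A_{X'})_+$, \eqref{cut} then gives $(f-1/2)_+\circ h^{-1}\precsim b$ for suitable $f$. So our map is continuous, and it extends to a map $\theta_h$ on $\widehat{A_X}$ by Corollary~\ref{extend}. The first formula passes from continuous functions to Lusin functions by continuity. The two formulas show that $\theta_{h^{-1}}\theta_h$ fixes $C(X)$ and the $u_g$, so it is the identity. By symmetry, $\theta_h$ is an isomorphism.
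\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Box extensions}\label{boxes}

\begin{defn}
Let $(Y,G)$ be a system. For $i\in\mathbb N$ let $0\le\alpha_i\le\beta_i\le1$ be functions on $Y$, with $\alpha_i$ lower and $\beta_i$ upper semicontinuous. Let $G$ act on the compact space
\[
X=\{(y,x)\in Y\times[0,1]^{G\times\mathbb N}\mid \alpha_i(gy)\le x_{g,i}\le\beta_i(gy)\text{ for all }g,i\}
\]
by $k(y,x)=(ky,(x_{g+k,i})_{g,i})$. If this action is minimal, we call $X$ a box extension of $Y$. Its dimension over an invariant probability measure $\mu$ on $Y$ is
\[
m_X(\mu)=\sum_i\mu(\alpha_i<\beta_i)\in[0,\infty].
\]
\end{defn}

Minimality does not restrict the base or the dimensions.

\begin{prop}\label{exist}
Let $Y$ have finitely many ergodic measures $\mu_1,\dots,\mu_n$, and let $m_1,\dots,m_n\in[0,\infty]$. Then $Y$ has a box extension $X$ with $m_X(\mu_j)=m_j$ for all $j$.
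\end{prop}

\begin{proof}
The $\mu_j$ are nonatomic and mutually singular. By inner regularity, for each $j$ and $0<r<1$ there is a closed nowhere dense set whose $\mu_j$-measure lies in $[r/2,r]$ and which is null for the other measures. So we can choose closed nowhere dense sets $C_i$, possibly empty, with $\sum_i\mu_j(C_i)=m_j$ for all $j$. We take $[\alpha_i,\beta_i]=[0,1]$ on $C_i$ and $\alpha_i=\beta_i=f_i$ elsewhere, for continuous functions $f_i:Y\setminus C_i\to[0,1]$ still to be chosen.

The points whose orbits miss all the $C_i$ form a dense $G_\delta$ set $Y_0$, over which the fibres of $X$ are singletons. Every nonempty closed invariant subset of $X$ maps onto $Y$, and so contains these singletons. It therefore suffices to make them dense.

Enumerate the triples $(P,V,t)$ in which $P\subset G\times\mathbb N$ is finite, $V$ is a member of a countable base which meets $\bigcap_{(g,i)\in P}g^{-1}C_i$, and $t\in(\mathbb Q\cap[0,1])^P$. For the $l$th triple choose $y_l\in V\cap Y_0$, outside the orbits of the earlier points, with $\dist(gy_l,C_i)<1/l$ for $(g,i)\in P$. Prescribe $f_i(gy_l)=t_{g,i}$ for $(g,i)\in P$. For each $i$, the prescribed points are distinct and form a closed discrete subset of $Y\setminus C_i$. So Tietze's theorem provides $f_i$. Given $(y,x)\in X$, any finitely many coordinates $x_{g,i}$ with $gy\in C_i$ are now approximated over points $y_l$ arbitrarily close to $y$. The remaining coordinates are given by functions that are continuous at $y$.
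\end{proof}

\begin{prop}\label{boxK}
If $X$ is a box extension of $Y$, the inclusion $A_Y\subset A_X$ is a $KK$-equivalence.
\end{prop}

\begin{proof}
Choose continuous $[0,1]$-valued functions $\alpha_i^{(l)}\uparrow\alpha_i$ and $\beta_i^{(l)}\downarrow\beta_i$. They define $G$-spaces $X_l$ which decrease to $X$. Each $X_l$ deformation retracts equivariantly onto the copy of $Y$ given by $x_{g,i}=\alpha_i^{(l)}(gy)$. Since $A_X=\varinjlim C(X_l)\rtimes G$, the inclusion is an isomorphism on $K$-theory. Now apply the UCT.
\end{proof}

\begin{prop}\label{boxoe}
Let $X$ and $X'$ be box extensions of systems $(Y,G)$ and $(Y',G')$ whose ergodic measures are $\mu_1,\dots,\mu_n$ and $\mu_1',\dots,\mu_n'$. Suppose that $m_X(\mu_j)=m_{X'}(\mu_j')$ for all $j$. Then there is a Lusin orbit equivalence $h$ from $X$ to $X'$, covering a Lusin orbit equivalence $h_0$ from $Y$ to $Y'$ which takes $\mu_j$ to $\mu'_j$.
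\end{prop}

\begin{proof}
Choose disjoint invariant Borel sets $Y_j$ carrying the $\mu_j$, and similarly $Y_j'$. We discard invariant null sets whenever necessary. Free ergodic probability measure preserving actions of infinite amenable groups are all orbit equivalent \cite{OW}. So there is an orbit equivalence $h_0$ taking $(Y_j,\mu_j)$ to $(Y_j',\mu_j')$ for each $j$.

Let $C=\{(y,i)\mid\alpha_i(y)<\beta_i(y)\}$, and define $C'$ in the same way. Call two points of $Y_j\times\mathbb N$ equivalent if their first coordinates lie in one orbit. This relation is ergodic and preserves the product of $\mu_j$ with counting measure. The parts of $C$ and of $(h_0\times\id)^{-1}(C')$ over $Y_j$ have the same measure, so the usual exhaustion argument gives a Borel bijection between them whose graph lies in the relation. Altogether we obtain a Borel bijection $\lambda:C\to C'$ which, for each remaining orbit $O$, maps $C_O=C\cap(O\times\mathbb N)$ onto $C'_{h_0(O)}$.

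A point of $X$ over $y\in O$ is the same thing as a function $\xi:C_O\to[0,1]$. The correspondence is
\[
x_{g,i}=\alpha_i(gy)+\xi(gy,i)\,(\beta_i(gy)-\alpha_i(gy)),
\]
where the second term is absent if $(gy,i)\notin C$. In these terms the action moves $y$ and fixes $\xi$. So
\[
h(y,\xi)=(h_0(y),\xi\circ\lambda^{-1})
\]
is an orbit equivalence with the same cocycles as $h_0$.

Each interval coordinate of $h(y,x)$ has the form $s(y)+t(y)x_{g(y),i(y)}$, with Borel functions $s,t,g,i$ of $y$. Apply Lusin's theorem, for the measure $\sum_j\mu_j$, to all these functions, to $h_0$ and to its cocycles. Every invariant measure on $X$ projects to a convex combination of the $\mu_j$. Hence $h$, $h_0$ and their cocycles are Lusin. The same argument applies to the inverses.
\end{proof}

Finally we identify $m_X$ with the mean dimension, by the method of \cite{LW}.

\begin{prop}\label{md}
If $X$ is a box extension of a uniquely ergodic system $(Y,\mu)$, then $\mdim(X)=m_X(\mu)$.
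\end{prop}

\begin{proof}
Give $X$ the metric $\max(d_Y(y,y'),\sup_i2^{-i}|x_{0,i}-x'_{0,i}|)$, and let $d_F$ be the maximum of its translates over a cube $F\subset G$. Recall that
\[
\mdim(X)=\lim_{\epsilon\to0}\lim_F\Widim_\epsilon(X,d_F)/|F|,
\]
where $\Widim_\epsilon$ is the least dimension of a polyhedron receiving a map with fibres of diameter less than $\epsilon$. Fix $l$, and put $C_i=\{\beta_i-\alpha_i\geq1/l\}$ and $m_l=\sum_{i\le l}\mu(C_i)$. The sets $C_i$ are closed, and $m_l\uparrow m_X(\mu)$ as $l\to\infty$.

By averaging, some $y$ has at least $m_l|F|$ pairs $(g,i)$ with $g\in F$, $i\le l$ and $gy\in C_i$. The fibre over $y$ contains a cube of side $1/l$ in these coordinates. By Lebesgue's covering theorem, $\Widim_\epsilon(X,d_F)\geq m_l|F|$ for $\epsilon<2^{-l}/l$.

For the other inequality, choose continuous $\rho_i:Y\to[0,1]$, equal to $1$ on $C_i$, with $\sum_{i\le l}\mu(\operatorname{supp}\rho_i)<m_l+1/l$. Let $\delta>0$. A uniquely ergodic system has mean dimension zero \cite{LW}. So for large $F$ there is a map $q$ from $Y$ to a polyhedron of dimension at most $|F|/l$, whose fibres have diameter less than $\delta$ after translation by any element of $F$. Consider the map
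\[
(y,x)\longmapsto\big(q(y),(\rho_i(gy)x_{g,i})_{g\in F,\,i\le l}\big).
\]
By unique ergodicity, for large $F$ it takes values in a polyhedron of dimension at most $(m_l+2/l)|F|$. If $\delta$ is small enough, independently of $F$, two points with the same image satisfy $|x_{g,i}-x'_{g,i}|<1/l$ for $g\in F$ and $i\le l$. When $\rho_i(gy)\geq1/2$, this follows from uniform continuity of $\rho_i$. Otherwise it follows from semicontinuity, since $\beta_i-\alpha_i<1/l$ on the compact set $\{\rho_i\le1/2\}$. Thus $\Widim_{2/l}(X,d_F)\le(m_l+2/l)|F|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result, applications and outlook}\label{outlook}

\noindent
Call a $^*$-homomorphism between algebras in $\Sr$ a \emph{measure isomorphism} if it extends to an isomorphism of their measure completions.

\begin{prop}\label{rigid}
Let $A,B\in\Sr$ be nuclear and nonunital. If $\varphi:A\to B$ is both a measure isomorphism and a $KK$-equivalence, then $\varphi$ is approximately unitarily equivalent to an isomorphism.
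\end{prop}

\begin{proof}
By Remark~\ref{basic}(iii), every nonzero element of $B_+$ dominates a nonzero element of $\varphi(A)_+$. So $\varphi(A)$ and $B$ define the same measure topology on $B$. It follows that $\varphi(A)\subset B$ is a dense inclusion, for which $\id_B$ is large.

Apply Theorem~\ref{lift} to $\id_B$ and the class $[\varphi]^{-1}$. We obtain a $KK$-equivalence $\psi:B\to A$ with $\varphi\psi=\lim_n\Ad(c_n)$, where the unitaries $c_n\in1+B$ converge in measure to a unitary $c\in1+\widehat B$. In particular $\varphi\psi\approx_{\mathrm u}\id_B$. If $\widehat\varphi$ denotes the extension of $\varphi$, then $\psi$ is the restriction of $\widehat\varphi^{\,-1}\Ad(c)$. So $\psi$ is again a measure isomorphism.

The same argument, applied to $\psi$, gives $\varphi':A\to B$ with $\psi\varphi'\approx_{\mathrm u}\id_A$. Then $\varphi'\approx_{\mathrm u}\varphi\psi\varphi'\approx_{\mathrm u}\varphi$, and hence $\psi\varphi\approx_{\mathrm u}\id_A$. Elliott's intertwining argument \cite[Corollary 2.3.4]{RorBook} completes the proof.
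\end{proof}

\begin{theorem}\label{main}
Let $A$ and $B$ be separable simple nuclear nonelementary \Cs-algebras of stable rank one, both unital or both nonunital. The following are equivalent.
\begin{enumerate}
\item $A\cong B$.
\item There are an isomorphism $\theta:\widehat A\to\widehat B$ of measure completions and an invertible $\kappa\in KK(A,B)$ such that
\[
(\iota_B)_*(\kappa)=[\theta\circ\iota_A]\quad\text{in }KK(A,\widehat B),
\]
and such that $\kappa_*[1_A]=[1_B]$ in the unital case.
\end{enumerate}
Given $\theta$ and $\kappa$, the isomorphism in \textup{(i)} can be chosen to induce $\kappa_*$ on $K$-theory.
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii), and suppose first that the algebras are nonunital. Since $\theta^{-1}$ is continuous, $\theta\iota_A$ is large by Remark~\ref{basic}(iii). Apply Theorem~\ref{lift} to the dense inclusion $B\subset\widehat B$. This gives $\varphi:A\to B$ with $[\varphi]=\kappa$ and $\varphi=\Ad(c)\theta\iota_A$, where $c\in1+\widehat B$ is the limit in measure of the unitaries $c_n$. Thus $\varphi$ is a measure isomorphism, and Proposition~\ref{rigid} applies.

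In the unital case, Corollary~\ref{extend}(ii) shows that $\theta^s$ and $\kappa$ satisfy (ii) for $\K\otimes A$ and $\K\otimes B$. So there is an isomorphism of these algebras inducing $\kappa_*$. It carries $1_A$ to a projection with the same $K_0$-class as $1_B$. By stable rank one the two projections are equivalent, so $A\cong B$.
\end{proof}

\begin{remark}\label{tame}
Let $B\in\Sr$ be unital and nuclear with strict comparison and $n$ extremal traces. By Remark~\ref{basic}(iv), $\widehat B$ is the direct sum of the $n$ corresponding GNS closures, each of which is the hyperfinite $\mathrm{II}_1$ factor by Connes' theorem. So $K_0(\widehat B)=\mathbb R^n$ is divisible and $K_1(\widehat B)=0$. For $A$ satisfying the UCT we therefore have
\begin{equation}\label{uct}
KK(A,\widehat B)\cong\operatorname{Hom}(K_0(A),\mathbb R^n).
\end{equation}
For two such algebras satisfying the UCT, condition (ii) thus says exactly that the Elliott invariants are isomorphic. This recovers the known classification theorem for finitely many extremal traces, and in particular the classification obtained in \cite{SW}.
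\end{remark}

We turn to consequences which need no regularity. The first applies to systems of any mean dimension.

\begin{cor}\label{dyn}
Let $(X,G)$ and $(X',G')$ be systems. Then $A_X\cong A_{X'}$ in each of the following cases.
\begin{enumerate}
\item There are a Lusin orbit equivalence $h$ and a unit preserving invertible $\kappa\in KK(A_X,A_{X'})$ with $(\iota_{A_{X'}})_*(\kappa)=[\theta_h\iota_{A_X}]$.
\item $G=G'$, and there is a factor map $\pi:X'\to X$ which induces an isomorphism in topological $K$-theory and whose fibres are singletons outside a set of capacity zero.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is Theorem~\ref{main} together with Proposition~\ref{oe}.

For (ii), the set $D_l\subset X$ of points whose fibres have diameter at least $1/l$ is closed and has capacity zero. By compactness of the space of invariant measures, it has an open neighbourhood $O_l$ with $\ocap(O_l)<2^{-l}\eta$, for any given $\eta>0$. The inverse $h$ of $\pi$ is defined and continuous on $X\setminus\bigcup_lO_l$. So $h$ is a Lusin orbit equivalence, and $\theta_h$ extends the inclusion $A_X\subset A_{X'}$. This inclusion is a $KK$-equivalence by the Pimsner--Voiculescu sequence and the UCT. Now apply (i).
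\end{proof}

For box extensions, the completion can be replaced by finitely many numbers.

\begin{theorem}\label{boxthm}
Let $X$ and $X'$ be box extensions of systems $(Y,G)$ and $(Y',G')$ whose ergodic measures are $\mu_1,\dots,\mu_n$ and $\mu'_1,\dots,\mu'_n$. Suppose that
\begin{enumerate}
\item there is an isomorphism $K_*(A_Y)\to K_*(A_{Y'})$ which preserves the unit and, for each $j$, identifies the states on $K_0$ induced by $\mu_j$ and $\mu_j'$;
\item $m_X(\mu_j)=m_{X'}(\mu_j')$ for each $j$.
\end{enumerate}
Then $C(X)\rtimes G\cong C(X')\rtimes G'$.
\end{theorem}

\begin{proof}
Let $i:A_Y\to A_X$ and $i':A_{Y'}\to A_{X'}$ be the inclusions. They are continuous in measure by \eqref{cos}, so they extend to maps $\widehat\imath$ and $\widehat\imath'$ of the completions. Take $h$ and $h_0$ from Proposition~\ref{boxoe}. The formulas of Proposition~\ref{oe} show that
\[
\theta_h\circ\widehat\imath=\widehat\imath'\circ\theta_{h_0}.
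\]

The bases have mean dimension zero \cite{LW}, so $A_Y$ and $A_{Y'}$ have strict comparison \cite{Niu}. Remark~\ref{tame} therefore applies to them, and $\theta_{h_0}$ maps the summand belonging to $\mu_j$ onto the one belonging to $\mu_j'$. By the UCT, lift the isomorphism in (i) to an invertible $\kappa_0\in KK(A_Y,A_{Y'})$. Then \eqref{uct} gives $(\iota_{A_{Y'}})_*(\kappa_0)=[\theta_{h_0}\iota_{A_Y}]$.

By Proposition~\ref{boxK}, the class $\kappa=[i']\circ\kappa_0\circ[i]^{-1}$ is defined, invertible and unit preserving. It satisfies
\[
(\iota_{A_{X'}})_*(\kappa)\circ[i]=[\widehat\imath'\theta_{h_0}\iota_{A_Y}]=[\theta_h\iota_{A_X}]\circ[i].
\]
Cancel $[i]$ and apply Corollary~\ref{dyn}(i).
\end{proof}

In the next statement, ordered $K$-theory means $(K_0,K_0^+,[1],K_1)$.

\begin{cor}\label{boxiff}
Let $X$ and $X'$ be box extensions of uniquely ergodic minimal homeomorphisms of infinite compact metric spaces. Then
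\[
C(X)\rtimes\mathbb Z\cong C(X')\rtimes\mathbb Z
\]
if and only if the two algebras have isomorphic ordered $K$-theory and $\mdim(X)=\mdim(X')$. Over each such base, every value of the mean dimension in $[0,\infty]$ occurs.
\end{cor}

\begin{proof}
Every state on $K_0(A_X)$ comes from a trace \cite{BR,Haa}. By Proposition~\ref{boxK} and unique ergodicity of the base, there is only one such state. An isomorphism of ordered $K$-theory therefore gives condition (i) of Theorem~\ref{boxthm}. By Proposition~\ref{md}, equality of the mean dimensions is condition (ii).

Conversely, the radius of comparison of the crossed product of a minimal homeomorphism is half the mean dimension \cite{OAI2}; this is the only place where that result is used. The last assertion follows from Propositions~\ref{exist} and~\ref{md}.
\end{proof}

For each $m\in[0,\infty]$ we thus obtain a class of crossed products, of radius of comparison $m/2$, which is classified by ordered $K$-theory. All of these classes have the same range of invariants, and only the class with $m=0$ contains $\JS$-stable algebras. As in \cite{SW}, all traces induce the same state on $K_0$. The base may be a Cantor system, an irrational rotation, or a uniquely ergodic minimal diffeomorphism of an odd sphere. Theorem~\ref{boxthm} also covers Windsor's diffeomorphisms with finitely many ergodic measures \cite{Win}, and it allows the two acting groups to have different ranks. In particular, the many choices made in Proposition~\ref{exist} to achieve minimality do not affect the crossed product.

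Theorem~\ref{main} does not classify the measure completions themselves, and we have done this only for box extensions over bases with finitely many ergodic measures. It would be interesting to know how much of the Lusin orbit equivalence class of a system can be recovered from its completion. It is also natural to ask for a computation of $K_*(\widehat{A_X})$, which would make the compatibility condition explicit when the fibres are not contractible. Finally, the essential use of stable rank one is the cancellation in Lemma~\ref{room}. We do not know whether some version of Theorem~\ref{main} holds for all separable simple nuclear \Cs-algebras.

\begin{thebibliography}{99}

\bibitem{Act} \emph{A classification theorem for amenable, strongly outer actions}, preprint, arXiv:2612.11494.

\bibitem{AAP} C. A. Akemann, J. Anderson and G. K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986).

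\bibitem{BR} B. Blackadar and M. R{\o}rdam, \emph{Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras}, J. Algebra \textbf{152} (1992).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. \textbf{224} (2021).

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, $K$-Theory \textbf{23} (2001).

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, J. Noncommut. Geom. \textbf{19} (2025).

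\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Remarks on Villadsen algebras}, J. Funct. Anal. \textbf{287} (2024).

\bibitem{EN17} G. A. Elliott and Z. Niu, \emph{The $C^*$-algebra of a minimal homeomorphism of zero mean dimension}, Duke Math. J. \textbf{166} (2017).

\bibitem{EN26} G. A. Elliott and Z. Niu, \emph{Mean dimension and radius of comparison}, arXiv:2610.11143.

\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem{FLL} X. Fu, K. Li and H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. Lond. Math. Soc. \textbf{106} (2022).

\bibitem{GS} J. Gabe and G. Szab\'o, \emph{The stable uniqueness theorem for equivariant Kasparov theory}, arXiv:2202.09809.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010).

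\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\mathcal Z$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{42} (2020).

\bibitem{Haa} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{Simple AH algebras with the same Elliott invariant and radius of comparison}, preprint, 2023.

\bibitem{Kas} G. G. Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory \textbf{4} (1980).

\bibitem{LiN} C. G. Li and Z. Niu, \emph{Stable rank of $C(X)\rtimes\Gamma$}, arXiv:2008.03361.

\bibitem{Lin01} H. Lin, \emph{Tracially AF $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem{Lin02} H. Lin, \emph{Stable approximate unitary equivalence of homomorphisms}, J. Operator Theory \textbf{47} (2002).

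\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000).

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209} (2012).

\bibitem{Nar} P. Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. \textbf{406} (2022).

\bibitem{Niu} Z. Niu, \emph{Comparison radius and mean topological dimension: $\mathbb Z^d$-actions}, Canad. J. Math. \textbf{76} (2024).

\bibitem{OAI1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{Radius of comparison equals half the mean dimension}, preprint, 2026, github.com/openai/math.

\bibitem{OW} D. S. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions I: The Rohlin lemma}, Bull. Amer. Math. Soc. \textbf{2} (1980).

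\bibitem{Oza} N. Ozawa, \emph{Dixmier approximation and symmetric amenability for $C^*$-algebras}, J. Math. Sci. Univ. Tokyo \textbf{20} (2013).

\bibitem{Phi} N. C. Phillips, \emph{Large subalgebras}, arXiv:1408.5546.

\bibitem{Ror92} M. R{\o}rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992).

\bibitem{RorBook} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{RS} M. R{\o}rdam and A. Sierakowski, \emph{Purely infinite $C^*$-algebras arising from crossed products}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{Sch20} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. \textbf{192} (2020).

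\bibitem{Sch24} C. Schafhauser, \emph{KK-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.

\bibitem{SW} K. R. Strung and W. Winter, \emph{UHF-slicing and classification of nuclear $C^*$-algebras}, J. Topol. Anal. \textbf{6} (2014).

\bibitem{Thi} H. Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

\bibitem{Tho} K. Thomsen, \emph{On absorbing extensions}, Proc. Amer. Math. Soc. \textbf{129} (2001).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. \textbf{185} (2017).

\bibitem{Toms} A. S. Toms, \emph{On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. \textbf{167} (2008).

\bibitem{Vil} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998).

\bibitem{Win} A. Windsor, \emph{Minimal but not uniquely ergodic diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{69} (2001).

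\end{thebibliography}

\end{document}
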